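# Unknotted critical points of the Möbius energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that O'Hara's Möbius energy has unknotted critical points of arbitrarily large energy. Thus the round circle is not the only critical unknot, and no gradient flow of the energy unties every unknot. This answers a question going back to Freedman, He and Wang.

## 1. Introduction

O'Hara [O] introduced knot energies in order to find canonical shapes of knots. The central example is the Möbius energy

$$E(X)=\iint\Big(\frac1{|X(u)-X(u')|^2}-\frac1{\mathscr D(u,u')^2}\Big)|X'(u)||X'(u')|\,du\,du',$$

where $\mathscr D$ is distance along the closed curve $X$. It is the case $(\alpha,p)=(2,1)$ of the family whose variations are studied by Kawakami and Nagasawa [KN].

By Hatcher's proof of the Smale conjecture [Ha], the space of unknots deformation retracts onto the round circles. It has been asked since the work of Freedman, He and Wang [FHW] whether descending $E$ realizes such a retraction, or whether there are other unknotted critical points. The following was known.

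- Round circles are the global minimizers, and every prime knot class contains a minimizer [FHW].
- Planar critical curves are circles (He [He]). The gradient flow converges to a circle from planar curves and from curves near a circle (Blatt [B2, B3]).
- In numerical experiments, descending $E$ unties complicated unknots (Kusner–Sullivan [KS]).
- Symmetry produces critical points in nontrivial knot classes (Kim–Kusner [KK]; Blatt–Gilsbach–Reiter–von der Mosel [BGRM]). It gives no topological obstruction for unknots, because every symmetric unknot is equivariantly isotopic to a round circle (Freedman–Luo [FL]).

To our knowledge, no non-round critical unknot was known.

**Theorem.** *For every $M>0$ there are a finite cyclic group acting freely by isometries on $S^3$ and an invariant real-analytic unknot $K\subset S^3$ with the following properties.*

1. *$E(K)>M$, and $K$ is a critical point of $E$ with respect to all variations. Its stereographic images are critical unknots in $\mathbb R^3$.*
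2. *Every smooth equivariant isotopy from $K$ to a curve of smaller energy passes through a curve of energy greater than $E(K)+M$.*

We do not claim that $K$ is a local minimizer under variations that break the symmetry.

**Idea of the proof.** The knot lies near the Clifford torus. One direction of the quotient is so short that each strand forms a sheet together with its translates. These sheets are under tension and repel each other logarithmically. We twist $k$ parallel strands many times at one place and untwist them at another. Each twist pinches the strands together, and between the pinches they bulge apart. The twists cancel topologically, but to cancel them the sheets must cross inside the bulge, which costs energy. The knot also has two U-turns per period. These cannot retract, because that would separate two adjacent pinches at a cost greater than the tension saved.

We use link signatures as almost additive invariants, in the spirit of Gambaudo–Ghys [GG], a Lipschitz truncation in the spirit of Acerbi–Fusco [AF], and Palais' symmetric criticality [P].

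**Quoted results.**

- **(E1)** $E$ is invariant under Möbius transformations of $\mathbb R^n$ that keep the curve bounded [FHW, KS].
- **(E2)** A constant-speed curve of finite energy is bi-Lipschitz and lies in $W^{3/2,2}$ [O, B1]. The energy is $C^1$ on the open set of bi-Lipschitz curves in $W^{3/2,2}\cap W^{1,\infty}$ ([BRS]; see also [KN]).
- **(E3)** A critical curve of finite energy, parametrized by arclength, is smooth [BRS] and analytic [BV].
- **(S1)** The signature of an oriented link is a concordance invariant. It is additive under split union, changes by at most $1$ under an oriented band move, and is bounded in modulus by the crossing number [M1].
- **(S2)** The signature plus the sum of the pairwise linking numbers does not depend on the orientation [M2].
- **(S3)** For even $w>0$, the torus link $T(n,nw)$ has signature $\pm\frac w2(n^2-\mathbf 1_{n\text{ odd}})+O(1)$. The sign depends only on the handedness [GLM].

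## 2. The symmetry and the averaged kernel

Throughout, $k$ is a sufficiently large odd integer, and $C,c>0$ are absolute constants. Put

$$j=\lceil k^{0.3}\rceil,\quad \sigma=k^{-0.47},\quad \theta=k^{-0.5},\quad U=k^{-0.58},\quad \delta=k^{-1.1},$$

$$\rho=k^{-10},\quad r=k^{-20},\quad \varepsilon=k^{-100},\quad w=2k^{30},$$

$$a=\lceil \exp(k^{0.96})\rceil,\quad \kappa=\pi/a,\quad m=2a^2/\varepsilon .$$

We write $\|t\|$ for the distance from $t$ to $\mathbb Z$.

Let $S\subset\mathbb C^2$ be the sphere of radius $1/\kappa$. The map

$$g(\zeta_1,\zeta_2)=e^{2\pi i/m}(e^{2\pi i/a}\zeta_1,\zeta_2)$$

generates a free action of $\mathbb Z_m$. A curve $X:\mathbb R/m\mathbb Z\to S$ is *symmetric* if $X(u+1)=gX(u)$.

Let $f_\lambda(x)=(|x|^2+\lambda^2)^{-1}$ and $f_*=f_{\varepsilon^2}-f_r$. With integrals taken in arclength, define

$$\mathcal E(X)=\frac{\varepsilon}{\pi m}E(X),\qquad 
\mathcal E_*(X)=\frac{\varepsilon}{\pi m}\Big(\iint_{X\times X} f_{\varepsilon^2}(x-x')-\frac{\pi}{\varepsilon^{2}}\operatorname{Length}(X)\Big).$$

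Chords are no longer than arcs, and $|x|^{-2}-f_{\varepsilon^2}(x)$ decreases with $|x|$. Hence $\mathcal E_*\le\mathcal E$. The functional $\mathcal E_*$ is continuous on $W^{1,2}$.

For $|z|<a/4$ we use the coordinates

$$\Psi(t,y,z)=\kappa^{-1}e^{i\kappa(y+\varepsilon t/a)}\big(\cos\eta\; e^{i\kappa t},\ \sin\eta\; e^{-i\kappa t}\big),\qquad \eta=\frac\pi4+\kappa z .$$

Translation by $(1,1,0)$ induces $g$. Translation by $(0,\varepsilon,0)$ induces $g^a$, which is multiplication by $e^{i\kappa\varepsilon}$. The period lattice of $\Psi$ has covolume $2a^2=m\varepsilon$. So in these coordinates $S/\mathbb Z_m$ is the quotient by $\mathbb Z\times\varepsilon\mathbb Z\times\{0\}$. The *shadow* of a curve is its projection to the cylinder with coordinates $(t \bmod 1,z)$.

Fix a level $z=\bar z$, and put $s=\cos2\eta(\bar z)$ and $p=\sqrt{1-s^2}$. Assume $|s|\le1/10$. On $|z-\bar z|\le1$ the metric agrees, up to a factor $1+O(1/a)$, with the flat metric

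$$p^2dt^2+(dy+s\,dt)^2+dz^2. \tag{1}$$

Define

$$G(t,z)=C_0+\lim_{n\to\infty}\Big(\sum_{|l|\le n}\big((t+l)^2+z^2+r^2\big)^{-1/2}-2\log n\Big),$$

where the absolute constant $C_0$ makes $G\ge0$ for $|z|\le4$. For $|t|\le\frac12$, $|z|\le4$ and $0\le n\le3$,

$$|\partial_z^nG|\le C(|t|+|z|+r)^{-1-n},\qquad 
\bar G(z):=\int_0^1G\,dt=\text{const}-\log(z^2+r^2). \tag{2}$$

**Lemma 1.** *There is $\Lambda=2\log a+O(1)$ such that, for $x=(t,y,z)$ and $x'=(t',y',z')$ within $1$ of the level $\bar z$,*

$$\frac\varepsilon\pi\sum_{n=1}^m f_r(\Psi x-g^n\Psi x')\ \ge\ \Lambda(1+0.4s^2)+G(t-t',z-z')-k^{-20}.$$

*If $s=0$, the left side differs from $\Lambda+G$ by at most $k^{-20}$.*

*Proof.* First sum over the powers of $g^a$. By the Fourier series of the Poisson kernel, this sum may be replaced by the average over the circle of unit scalars, with relative error $O(e^{-cr/\varepsilon})$. The mean of $(A-B\cos\phi)^{-1}$ is $(A^2-B^2)^{-1/2}$. Also

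$$1-\kappa^4|\langle\Psi x,\Psi x'\rangle|^2=\sin^2(\eta-\eta')+\sin2\eta\,\sin2\eta'\,\sin^2\kappa(t-t').$$

Up to an error smaller than every power of $1/k$, the left side is therefore

$$\sum_{n \bmod a}\big(p^2\kappa^{-2}\sin^2\kappa(t-t'+n)+(z-z')^2+r^2\big)^{-1/2}.$$

We may assume $|t-t'|\le\frac12$ and $|n|\le a/2$.

Let $p=1$. For $|n|\le\sqrt a$, replace the sine by its argument. The sum of the other terms is independent of $x,x'$ up to $O(a^{-1/2})$. This gives $\Lambda+G$.

Decreasing $p$ increases every term. It multiplies the terms with $|n|\ge100$ by at least $1+0.45s^2$, and those terms sum to $\Lambda-O(1)$. ∎

Put $T=k\Lambda\asymp k^{1.96}$. This is the effective tension of a strand.

The short-range interaction of a strand with its own translates is described by

$$N(x)=\frac\varepsilon\pi\sum_{n\ne0}f_*(x+n\varepsilon e_y),\qquad \tau=\int_{\mathbb R}N(ue_t)\,du=O(\log k).$$

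We use $N$ in both the standard metric and the metric (1), while $\tau$ always refers to the standard metric. The function $f_*$ is convex and decreasing in $|x|^2$. Pairing $n$ with $-n$ shows that, in either metric, $|x|\le u$ implies that $N(x)$ is at least the standard value $N(ue_t)$. Since $N(ue_t)\le C\min(u^{-1},r^2u^{-3})$, every arc $\alpha$ satisfies

$$\iint_{\alpha\times\alpha}N(x-x')\ge\tau\operatorname{Length}(\alpha)-Cr. \tag{3}$$

**Lemma 2.** *Let $X$ be a smooth embedded symmetric curve within $1$ of the level $\bar z$, with $\mathcal E_*(X)\le k^3$. Cut one period into arcs $\alpha_i$ and lift them to $\mathbb R^3$. Measure lengths in the metric (1), and let $\lambda$ be the total length. Then*

$$\mathcal E_*(X)\ge\Lambda(1+0.4s^2)\lambda^2+W-k^{-5},\qquad 
W=\sum_{i,l}\iint_{\alpha_i\times\alpha_l}G+\sum_i\iint_{\alpha_i\times\alpha_i}N\ \ge 0 .$$

*Proof.* Write $f_{\varepsilon^2}=f_r+f_*$ and apply Lemma 1 to $f_r$. In the integral of $f_*\ge0$, the pairs with $\mathscr D\le1$ pay for the subtracted length term, up to $O(\lambda\varepsilon/r)$. This already gives $\lambda\le k^2$.

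Of the other pairs, keep $(x,g^{an}x')$ with $x,x'$ on the same arc and $0<|n|<a/\varepsilon$, together with their $\mathbb Z_m$-images. Since $\Psi$ is $(1+O(1/a))$-Lipschitz for (1), these pairs give the $N$-terms with negligible error. ∎

## 3. A convex reduced energy

Call the indices $1,\dots,k$ *inner* and the indices $0,k+1$ *outer*. Put $q_i=1$ for inner $i$ and $q_i=j$ for outer $i$.

A *system* $Z$ consists of Lipschitz graphs $\gamma_i(t)=(t,y_i(t),z_i(t))$, $0\le i\le k+1$, with $z_i$ and $y_i'$ of period $1$, such that

$$|z_i|\le2,\qquad |z_i'|\le10q_i\sigma,\qquad y_i=0\ \text{ for inner }i,$$

$$|y_0'-j|\le10j^2\sigma,\qquad |y_{k+1}'+j|\le10j^2\sigma .$$

It is *balanced* if $\int_0^1y_0'=j+1$ and $\int_0^1y_{k+1}'=-j$.

In the standard metric let $\omega_i=|\gamma_i'|=q_i(1+O(q_i\sigma))$, $L_i=\int_0^1\omega_i$ and $L=\sum L_i$. Define

$$F(Z)=\Lambda L^2+\sum_{i,l}W_{il}+\tau\sum_{i=1}^kL_i+\mathcal N_0+\mathcal N_{k+1},$$

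$$W_{il}=\int_0^1\!\!\int_0^1G\big(t-t',z_i(t)-z_l(t')\big)\,\omega_i(t)\omega_l(t')\,dt'dt,$$

$$\mathcal N_i=\int_0^1\!\!\int_{\mathbb R}N\big(\gamma_i(t)-\gamma_i(t')\big)\,\omega_i(t)\omega_i(t')\,dt'dt .$$

Let $V_l(t,z)=\int_0^1G(t-t',z-z_l(t'))\omega_l(t')\,dt'$ and $d=z-z_l(t)$. Freezing $z_l(t')$ at $t'=t$ and using (2) gives

$$|V_l-q_l\bar G(d)|\le Cq_l^2\sigma\log k,\qquad 
|\partial_z^nV_l-q_l\bar G^{(n)}(d)|\le \frac{Cq_l^2\sigma}{(|d|+r)^{n}}\quad(n=1,2). \tag{4}$$

If $x$ is a chord of one graph with $t$-component $u$, then $|x+n\varepsilon e_y|\ge\max(|u|,c\varepsilon/j)$ for $n\ne0$. Summing over $n$ gives, for $0\le l\le2$,

$$|u|^l|\nabla^lN(x)|\le CN^*(u),\qquad N^*(u)=\min\Big(\frac{j^2}\varepsilon,\ \frac\varepsilon{u^2}+\frac1{|u|},\ \frac{r^2}{|u|^3}\Big). \tag{5}$$

Here $\int N^*\le Cj$ and $\int|u|N^*\le Cr$. We record two consequences.

- **(R1)** Pieces of a system with total length $b$ contribute at most $Cbk\log k$ to $F-\Lambda L^2$.
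- **(R2)** If two systems agree outside $J\subset\mathbb R/\mathbb Z$, their terms $\mathcal N_i$ differ by $O(j^3|J|)$. The change in $W_{il}$ equals the change in $q_iq_l\int\bar G(z_i-z_l)\,dt$, up to $O(q_iq_l\,j\sigma\,|J|\log k)$.

For (R2), change one argument of $W_{il}$ at a time and apply (4).

Let $\mathcal Y$ be the convex set of balanced systems whose gaps $d_i=z_{i+1}-z_i$ are all at least $\rho$.

**Lemma 3.** *$F$ is convex on $\mathcal Y$. Moreover, for $Z,Z^*\in\mathcal Y$,*

$$F(Z)+F(Z^*)-2F\Big(\frac{Z+Z^*}2\Big)\ge c\sum_{i=1}^{k-1}\int_0^1\Big(T\,|(d_i-d_i^*)'|^2+\frac{(d_i-d_i^*)^2}{(d_i+d_i^*)^2}\Big)dt .$$

*Proof.* Let a dot denote differentiation along a segment in $\mathcal Y$, and put $\xi_i=(\dot y_i/j,\dot z_i)$. Direct computation gives $|\dot\omega_i|\le Cq_i|\xi_i'|$ and $\ddot\omega_i\asymp|\xi_i'|^2/q_i$. So the $\tau$-term is convex, and the second derivative of $\Lambda L^2$ is at least

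$$cT\sum_i q_i^{-1}\|\xi_i'\|_2^2. \tag{6}$$

Consider $W_{il}$, with $|t-t'|\le\frac12$. Put

$$d=|z_i(t)-z_l(t)|,\qquad \beta=\dot z_i(t)-\dot z_l(t),\qquad \Delta=|t-t'|+d+r.$$

Let $H$ be the sum of $|\xi_i'(t)|$, $|\xi_l'(t')|$ and the mean of $|\xi_l'|$ between $t$ and $t'$. Then $\dot z_i(t)-\dot z_l(t')=\beta+O(\Delta H)$. By (2), the second derivative of the integrand is

$$\beta^2\,\partial_z^2G\;\omega_i\omega_l+O\big(q_iq_l(|\beta|H\Delta^{-2}+H^2\Delta^{-1})\big).$$

For $i\ne l$ we have $d\ge\rho\gg r$. By (4), the first term integrates to at least $\frac12q_iq_l\int\beta^2/d^2$. Use Young's inequality together with

$$\int\Delta^{-3}dt'\le d^{-2},\qquad \iint H^2/\Delta\le C\log k\,(\|\xi_i'\|_2^2+\|\xi_l'\|_2^2).$$

We obtain

$$\ddot W_{il}\ge q_iq_l\Big(\frac14\int\frac{\beta^2}{d^2}-C\log k\,(\|\xi_i'\|_2^2+\|\xi_l'\|_2^2)\Big).$$

For $i=l$ we have $\beta=0$, and the same bound holds without its first term. Similarly, (5) gives $|\ddot{\mathcal N}_i|\le Cj^5\|\xi_i'\|_2^2$.

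All negative terms are absorbed by (6), since $kj^2\log k+j^6=o(T)$. Integrating along the segment proves the inequality. ∎

Let $\mathcal Z\subset\mathcal Y$ be defined by $z_i(0)=i\rho$ for all $i$. Put $F_0=\inf_{\mathcal Z}F$, and fix $Z^*\in\mathcal Z$ with $F(Z^*)\le F_0+1/k$.

Let $d_\pm$ be the maximum of $d_i^*(t)$ over $1\le i\le k-1$ and $t\in I_\pm=\pm[\frac18,\frac38]$. Choose $i_\pm$ and $u_\pm\in I_\pm$ at which it is attained.

**Lemma 4.** *$F_0=(1+o(1))\Lambda k^2$ and $d_\pm\ge ck^{-1.51}$.*

*Proof.* By (4) and (5), every system satisfies

$$F=\Lambda L^2-\sum_{1\le i\ne l\le k}\int_0^1\log\big((z_i-z_l)^2+r^2\big)dt+O(k^2).$$

Balanced systems have $L\ge L_{\min}:=k+\sqrt{1+j^2}+\sqrt{1+(j+1)^2}$. The system with linear $y_i$ and $z_i=i\rho+ik^{-1.48}\|t\|$ has $L\le L_{\min}+Ck^{0.04}$. Hence

$$F_0\le\Lambda L_{\min}^2+2k^2\cdot0.48\log k+Ck^2 .$$

Together with $F\ge\Lambda L_{\min}^2$, this proves the first claim.

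The inner graphs of $Z^*$ are within $C\sigma$ of each other everywhere, and within $kd_\pm$ on $I_\pm$. Hence

$$F(Z^*)\ge\Lambda L_{\min}^2+2k^2\Big(\frac34\cdot0.47\log k+\frac14\log\frac1{kd_\pm}\Big)-Ck^2 .$$

Comparing the two bounds gives $kd_\pm\ge ck^{-0.51}$. ∎

## 4. The model unknot

Mollify $Z^*$ in $t$ at scale $\rho$. By convexity and translation invariance, this does not increase $F$. Normalize $y_i(0)=0$, and regard the graphs as curves in the quotient near $z=0$, where $s=0$.

Put $R=k\rho$. We modify the graphs smoothly over $|t|\le5R$. On the four successive intervals of length $R$ in $[-5R,-R]$, do the following.

1. Interpolate to the lines $y=0$, $z=i\rho$.
2. Move the inner strands to $z=\rho+(i-1)\varepsilon/(10k)$.
3. Rotate the inner strands $w$ full turns about the line $y=0$, $z=\rho$.
4. Undo step 2.

Over $[R,5R]$, make the mirror-image construction, which has the opposite twist. Over $[-R,R]$, join the ends in the plane $y=0$ without crossings:

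- for $0\le i\le k-1$, an arc $A_i$ joins left end $i$ to right end $i+2$;
- an arc $A_k$ joins the left ends $k$ and $k+1$;
- an arc $A_{-1}$ joins the right ends $0$ and $1$.

These arcs can be kept $c\rho$ apart, and the whole curve has curvature at most $Cj/\rho$.

From one modified region to the next, strand $i$ advances by the lattice vector

$$v_0=(1,j+1,0),\qquad v_{k+1}=(1,-j,0),\qquad v_i=e_t=(1,0,0)\quad(1\le i\le k).$$

The quotient curve runs forward along strands $0,2,\dots,k+1$ and back along strands $k,k-2,\dots,1$. So it is connected, with total displacement $(1,1,0)$. It defines a smooth embedded symmetric curve $X_0$.

**Lemma 5.** *$X_0$ is unknotted, and $\mathcal E(X_0)\le F_0+2/k$.*

*Proof.* Between a right twist and the next left twist, the inner strands lie in $y=0$, and no other strand has its shadow between theirs. Squeeze them into a tube of radius less than $\varepsilon/4$, and rotate the tube to cancel both twists.

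The shadow is now an essential simple closed curve in the cylinder. Isotope it to $z=0$, and then make $y$ linear. This isotopy lifts to $S$ and ends at $\Psi(\mathbb R(1,1,0))$. That curve is the torus knot $T(m/a+1,1)$, an unknot.

For the energy, split $|x|^{-2}=f_r+(|x|^{-2}-f_r)$. The modified part has length $O(kR)$ per period. By Lemma 1, the first kernel contributes the terms $\Lambda L^2+\sum W_{il}$ of the mollified system, up to $O(TkR)$.

The second kernel is at most $\min(|x|^{-2},r^2|x|^{-4})$. A ball of radius $u$ contains length at most $Cku(1+u/\varepsilon)$ of $X_0$. This gives the following contributions to $\mathcal E$.

- Pairs at distance at least $\rho/10$ contribute $O(k^2r^2/\rho^2)$.
- Pairs with $\mathscr D\le\rho^2$, taken with the subtracted term $\mathscr D^{-2}$, contribute at most $C\varepsilon kj^2$ by the curvature bound.
- Other pairs with a point over $|t|\le6R$ are at distance at least $c\varepsilon/k$. They contribute $O(k^3R)$.
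- Other pairs on a single lift of one graph contribute $O(\varepsilon k\rho^{-2})$.

The remaining pairs lie on different $y$-translates of one graph. There the kernel is $(1+O(\varepsilon))f_*$. For an outer graph they contribute at most $(1+O(\varepsilon))\mathcal N_i$. On an inner graph, an arc of length $u$ has a horizontal chord of length $u(1-O(\min(\sigma,u/\rho)))$. By (5), these pairs contribute at most $\tau L_i+Cr/\rho$.

The errors sum to less than $1/k$. ∎

## 5. Locked curves

### 5.1 A signature invariant

For an oriented link $\mathcal L$ with $k$ components, put

$$\Sigma(\mathcal L)=2^{-k}\sum_{I\subset\{1,\dots,k\}}(-1)^{|I|}\operatorname{sign}(\mathcal L_I).$$

Here $\mathcal L_I$ is the sublink indexed by $I$, and the empty link has signature $0$.

Suppose a diagram of $\mathcal L$ contains disjoint discs. Suppose it meets their boundaries in at most $n$ points in total and has at most $n$ crossings outside them. For each sublink, close its tangle in each disc by crossingless oriented arcs, using a rule that depends only on that tangle.

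At most $n$ band moves split off these closures and leave a diagram with at most $n$ crossings. By (S1), the signature of the sublink is the sum of the signatures of the closures, up to $2n$. If a disc misses component $i$, its contributions from $I$ and $I\triangle\{i\}$ cancel in $\Sigma$. This proves:

**(Locality)** Up to an error $2n$, only discs that meet all $k$ components contribute to $\Sigma(\mathcal L)$.

### 5.2 Definition

A *string link* is a union of disjoint arcs in a slab, each joining the two boundary planes.

A smooth embedded symmetric curve is *locked* if it satisfies (L1)–(L5) below.

**(L1)** It lies in the chart $\Psi$. Along it, $z$ oscillates by at most $1$ and $|\cos2\eta|\le1/10$.

**(L2)** There are $t_-<t_+<t_-+1$ such that the quotient curve meets each level $t=t_\pm$ transversally in exactly $k+2$ points, labelled $0,\dots,k+1$. These points cut it in the pattern of the model. That is, the pieces have lifts $A_{-1},\dots,A_k$ in $t_-\le t\le t_+$, joining the labels as in Section 4, and lifts $B_0,\dots,B_{k+1}$ in $t_+\le t\le t_-+1$. The arc $B_i$ runs from right end $i$ of the $A$'s to the translate by $v_i$ of their left end $i$.

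**(L3)** With $t_*=\max_{A_k}t$, we have $|t_\pm-t_*-u_\pm|\le\delta$.

**(L4)** At $t_\pm$, the points with labels at most $i_\pm$ have smaller $z$ than all the other points.

For the last condition, consider the tangle $A_1\cup\dots\cup A_k\subset\mathbb R^3$. A *completion* of it is a $k$-component link obtained as follows. Attach a string link on each side, with free ends on a line parallel to the $z$-axis, in the order of their labels. In the left string link, a plane $z=\text{const}$ must separate the labels at most $i_-$ from the others. Then join the two free ends of each component, using a pattern with $O(k)$ straight edges that is fixed once and for all.

Let $\Sigma_-$ be the minimum of $|\Sigma|$ over all completions. Define $\Sigma_+$ in the same way from $A_{-1}\cup\dots\cup A_{k-2}$, with the separation required on the right, at $i_+$.

**(L5)** $\Sigma_-\ge w/8$ and $\Sigma_+\ge w/8$.

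**Lemma 6.**

1. *The numbers $\Sigma_\pm$ are unchanged by isotopies in which the ends move in their planes and (L4) persists. They are also unchanged by attaching, at $t_-$ or $t_+$, a string link in which a plane $z=\text{const}$ separates the two groups in (L4).*
2. *The model $X_0$ is locked.*
3. *If a locked curve has length at most $2k$ per period, then some box of diameter at most $2\rho$ meets all of $A_1,\dots,A_k$. The same holds for $A_{-1},\dots,A_{k-2}$.*

*Proof.* We treat $\Sigma_-$. The argument for $\Sigma_+$ is symmetric.

(1) Motion of the ends can be absorbed into the completions. If a string link $B$ is attached, every completion of the new tangle is a completion of the old one. Conversely, insert the mirror image $\bar B$ into a completion of the old tangle. Since $\bar BB$ is concordant to the trivial string link, this gives a completion of the new tangle with the same $\Sigma$.

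(2) Take $t_\pm=u_\pm$. Then (L1)–(L4) hold by construction.

Project any completion along $y$. Use five discs: the two twists, the right string link, and the two parts of the left string link. There are $O(k^2)$ crossings outside them. The upper left string link misses $A_1$. The lower left string link, the right twist and the right string link all miss $A_k$. So only the left twist contributes.

That twist contains one strand of each component. We use the braid closure for its subtangles. The corrections from (S2) are sums over pairs of components, so they cancel in $\Sigma$. By (S3),

$$|\Sigma|=\Big|2^{-k}\sum_{n=0}^k(-1)^n\binom kn\frac w2\big(n^2-\mathbf 1_{n\text{ odd}}\big)\Big|+O(k^2)=\frac w4+O(k^2).$$

(3) By averaging, some translate of the cubical grid of mesh $\rho$ meets the tangle transversally in at most $Ck/\rho$ points. Together with the planes $t=t_\pm$, it cuts the slab into boxes. Choose a completion whose added part has $O(k)$ straight edges.

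Shrink the contents of each box towards its centre, joining the ends radially to their old positions. This is an isotopy. In a generic projection, sufficiently small shrunken boxes lie in disjoint discs, and each disc meets only components that met its box. Outside the discs there are $O(k/\rho)$ straight segments.

If no box met all components, locality would give $|\Sigma|\le C(k/\rho)^2=Ck^{22}$. This contradicts (L5). ∎

## 6. The energy barrier

**Lemma 7.** *Let $\alpha\subset\mathbb R^3$ be a rectifiable arc of length at most $3k$ with distinct endpoints, and let $e$ be the unit direction of its chord. One can replace disjoint subarcs by their chords, and find $b\ge0$, such that:*

- *the new unit tangents are within $\sigma/8$ of $e$;*
- *the replaced subarcs have total length at most $b$;*
- *no point moves by more than $\sigma b$;*
- *the length drops by at least $k^{-0.95}b-k^{-10}$.*

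*Proof.* Parametrize by arclength. Put $\psi=|\alpha'-e|$ and $\sigma_n=16^{-n}\sigma$ for $1\le n\le2000$. Let $O_n$ be the union of the relatively open intervals on which the mean of $\psi$ exceeds $\sigma_n$.

Almost everywhere outside $O_n$ we have $\psi\le\sigma_n$. On a component of $O_n$ other than the whole interval, the mean of $\psi$ is at most $\sigma_n$, since otherwise the component could be extended. So replacing all components by chords gives unit tangents $e_n$ with $|e_n-e|\le2\sigma_n$.

Put $b_n=2\sigma_n^{-1}\int_{O_n}\psi$. No point moves by more than $\sigma_nb_n$. Covering by intervals with overlap at most two gives $|O_n|\le b_n$. Hence

$$\int_{O_n}\psi\le\int_{\psi>\sigma_n/4}\psi+\frac12\int_{O_n}\psi,\qquad\text{so}\qquad 
b_n\le16\sigma_n^{-2}\int_{\psi>\sigma_n/4}\psi^2 .$$

The drop in length $\Delta_n=\frac12\int_{O_n}|\alpha'-e_n|^2$ therefore satisfies $\Delta_{n+1}\ge\sigma_n^2b_n/128$.

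If $\Delta_n\ge k^{-0.95}b_n$ for some $n$, use that $n$. Otherwise $b_n\le Ck^{-0.01}b_{n+1}$ for all $n<2000$. Since $b_{2000}\le Ck^2$, we get $b_1\le k^{-10}$, and $n=1$ works. ∎

**Proposition 8.** *Let $X$ be locked, with $\mathcal E_*(X)\le F_0+U$. After a translation of the coordinates, the following hold.*

1. *Along $X$ we have $|z|\le1/4$ and $|\cos2\eta|\le1/k$. Also $|t_*|\le k^{-2}$.*
2. *The quotient curve consists of $k+2$ arcs, each with a lift whose ends are within $k^{-2}$ of the planes $t=0$ and $t=1$. The total variation of $t$ is at most $k+2+\delta/10$.*
3. *There are heights $\zeta_\pm$ separating the two groups in (L4), such that the shadow misses the rectangles $|t-u_\pm|\le3\delta$, $|z-\zeta_\pm|\le k^{-2}$.*

*Proof.* We turn $X$ into an element of $\mathcal Z$ and keep track of the energy. This comparison need not preserve any knot type.

**Step 1: cutting.** By Lemmas 2 and 4, the length per period is $\lambda\le(1+o(1))k$. Lemma 6(3) gives points

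$$P_i\in A_i\quad(1\le i\le k),\qquad Q_i\in A_i\quad(-1\le i\le k-2),$$

within $2\rho$ of $P:=P_k$ and $Q:=Q_{-1}$ respectively.

Take $s$ and $p$ at the level of $P$, and translate the coordinates so that $P=0$. Let $(t_Q,z_Q)$ be the $(t,z)$-coordinates of $Q$, and put $h=|(t_Q,z_Q)|$ and $u_Q=\|t_Q\|$. By (L3), $|t_Q|\le\frac34+2\delta$, so $|t_Q|\le4u_Q$.

Cut at $Q_{-1},Q_0,P_1,\dots,P_k$. This gives arcs $\alpha_i\supset B_i$ with the following ends, up to $O(\rho)$:

| arc | from | to |
|---|---|---|
| $\alpha_0$ | $Q$ | $Q+v_0$ |
| $\alpha_1,\alpha_2$ | $Q$ | $e_t$ |
| $\alpha_3,\dots,\alpha_k$ | $0$ | $e_t$ |
| $\alpha_{k+1}$ | $0$ | $v_{k+1}$ |

The vector $e_t$ has length $1$ in (1). So $\alpha_3,\dots,\alpha_k$ have total length $\lambda_1=(1+o(1))k$, and the other four arcs have length $o(k)$. It follows that $W=o(\Lambda k^2)$ in Lemma 2.

Use $y+st$ as the new $y$-coordinate. Standard lengths now exceed lengths in (1) by a factor between $1$ and $1/p$. Project the inner arcs to $y=0$. By Minkowski's inequality, the projections of $\alpha_3,\dots,\alpha_k$ have total standard length $\lambda_2$ with

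$$p^2\lambda_2^2+(k-2)^2s^2\le\lambda_1^2+Ck^2\rho .$$

Thus $\lambda_2\le\lambda_1+o(k)s^2+Ck\rho$.

Add short segments to make the ends exact. Prefix the projections of $\alpha_1$ and $\alpha_2$ with the segment from $0$ to $(t_Q,0,z_Q)$. All inner arcs now run from $(0,0,0)$ to $(1,0,0)$. The total standard length of the $k+2$ arcs is at most

$$\lambda+o(k)s^2+2h+Ck\rho .$$

**Step 2: straightening.** Apply Lemma 7 to each arc, obtaining numbers $b_i$, and put $b=\sum b_i$. The resulting graphs extend periodically to a system with $|z_i'|\le q_i\sigma$. Straightening lowers the term $\Lambda L^2$ by at least $ck^{1.01}b-k^{-5}$.

The retained pieces of the $\alpha_i$ contribute at most $p^{-2}W+k^{-5}$ to the other terms of $F$. Here we use $G\ge0$, the monotonicity of $f_*$, and (3) for the $\tau$-term. By (5), pairs from different periods contribute only $O(j^2r)$ to $\mathcal N_i$. By (R1), the new pieces contribute at most $C(b+h+k\rho)k\log k$.

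The term $0.4\Lambda s^2\lambda^2$ in Lemma 2 absorbs all errors of the form $o(\Lambda k^2)s^2$. Therefore

$$F\le\mathcal E_*(X)-ck^{2.96}s^2-ck^{1.01}b+CTh+k^{-4}. \tag{7}$$

**Step 3: adjusting the outer graphs.** Subtract $st$ from $y_0$ and $y_{k+1}$. This balances the system. On the two outer graphs,

$$\frac{\partial\omega_i}{\partial y_i'}=\pm\Big(1-\frac1{2j^2}\Big)+O(\sigma/j),$$

with opposite signs. So $L$ changes by $O(|s|\sigma/j)$. By (4) and (5), $F$ changes by at most

$$C|s|\,(T\sigma/j+k\log k+j^3)\le Ck^{1.19}|s| .$$

By Young's inequality, this is at most $CU$ plus half of the $s^2$-gain in (7).

Next, $|z_0(0)|\le2h$. Subtract $\operatorname{sgn}(z_0(0))\,(|z_0(0)|-j\sigma\|t\|)_+$ from $z_0$. This changes $z_0$ on a set of measure at most $Ch/(j\sigma)$. By (R2), the cost per unit measure is $O(Tj\sigma^2+kj\log k+j^3)$. The total cost is $O(k^{1.49}h)=O(Th)$. Now $z_i(0)=0$ for all $i$.

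**Step 4: opening the second pinch.** For $1\le i\le k-2$, the arc $A_i$ lies in the union of $\alpha_{i+2}$ and a translate of $\alpha_i$. Their straightenings form a Lipschitz graph over $[-1,1]$. Its value at $t_Q$ is within $C(\sigma b_i+\sigma b_{i+2}+\rho)$ of $z_Q$. This controls $k-2$ of the inner values $z_l(t_Q)$. All $k$ of them satisfy $|z_l(t_Q)|\le\sigma u_Q$.

Sort the inner graphs pointwise, so that $z_1\le\dots\le z_k$. This does not change $F$. Put

$$\nu_i=\operatorname{sgn}\Big(i-\frac{k+1}2\Big),\qquad D=\frac1{k-1}\sum_{i=1}^k\nu_iz_i\ge0 .$$

Averaging the bounds above gives

$$h\le C\Big(u_Q+\frac{\sigma b}k+\rho\Big),\qquad D(t_Q)\le C\Big(\frac{\sigma(b+u_Q)}k+\rho\Big). \tag{8}$$

We claim that $F$ can be decreased by at least

$$ck^{1.97}h-Ckb-k^{-4}. \tag{9}$$

If $u_Q\le\rho$ or $D(t_Q)>\theta u_Q/100$, then (8) gives $h\le C(k^{-0.97}b+k\rho)$. In that case (9) is nonpositive and we change nothing.

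Otherwise, define

$$\chi_u(t)=\big(u-\big|\|t\|-u\big|\big)_+,\qquad \phi=(\theta\chi_{u_Q}-D)_+ ,$$

and replace each inner $z_i$ by $z_i+\nu_i\phi$. The change occurs on a set of measure at most $4u_Q$. There, $\sum z_i'^2$ increases by

$$(k-1)\big((D+\phi)'^2-D'^2\big)\le k\theta^2.$$

So the length terms increase by at most $CTk(\theta^2+\sigma^4)u_Q\le Ck^{1.96}u_Q$.

No distance between inner graphs decreases. On an interval of length $c\theta u_Q/\sigma$ around $t_Q$, we have $D\le\theta u_Q/50$ and $\phi\ge\theta u_Q/2$. The mean of $z_i-z_l$ over pairs with $\nu_i=1$, $\nu_l=-1$ is $2D$. At each point of this interval, at least half of these differences therefore grow from at most $\theta u_Q/12$ to at least $\theta u_Q\gg r$.

By (R2), the gain is at least $ck^2\theta u_Q/\sigma=ck^{1.97}u_Q$. The errors, including the interaction with the outer graphs, are $O(k^{1.83}u_Q\log k)$. Together with (8), this proves (9).

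The gain (9) absorbs the cost $CTh=O(k^{1.96}h)$. The inner graphs have moved by at most $h$, and their slopes are now at most $3\sigma$.

**Step 5: moving the outer graphs outside.** Write $z=z_{k+1}$. Let $u_{k+1}$ be the largest value of $\|t\|$ at which $|z(t)|\le j\theta\|t\|/100$. Replace $z$ by

$$\max\big(z,\ 6\sigma\|t\|-z,\ j\theta\chi_{u_{k+1}}\big).$$

The new graph lies above all inner graphs, and at each $t$ it is no closer to any of them than before.

On an interval of length $c\theta u_{k+1}/\sigma$, all these distances grow from at most $j\theta u_{k+1}/20$ to at least $j\theta u_{k+1}/3$. By (R2), the gain is at least $ck^{1.27}u_{k+1}-k^{-4}$. The last term covers the case $u_{k+1}\le\rho$.

Let $J$ be the set on which $z$ changes. The length increases by at most $C(j\theta^2u_{k+1}+\sigma^2|J|)$. So all costs and errors together are at most

$$Ck^{1.26}u_{k+1}+k^{1.14}|J| .$$

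If $u_{k+1}\ge1/10$, or if $z>0$ for $\|t\|>u_{k+1}$, then $|J|\le10u_{k+1}$. In the remaining case, $z<0$ for $\|t\|>u_{k+1}$. By (L3), one of $t_\pm$ has $\|t_\pm\|>1/10$, and there $z<-j\theta/1000$. But by (L4), $\alpha_{k+1}$ lies above $\alpha_1$ at that level. The displacement bounds then force $\sigma b+h\ge cj\theta$. In every case,

$$|J|\le C(u_{k+1}+k^{-0.27}b+k^{0.2}h).$$

So the costs are absorbed by the gains already obtained. Treat $-z_0$ in the same way, comparing $\alpha_0$ with $\alpha_k$. This defines $u_0$.

**Step 6: separating the graphs.** The graphs are now weakly ordered. Replace $z_i$ by $z_i+i\rho$. By (4), $\partial_zV_l\le-q_l/(2d)$ for $d\ge r$, and $\partial_zV_l\le q_l/r$ for $0\le d\le r$. Since $\log(\rho/r)>2$, no $W_{il}$ increases.

We have obtained $Z\in\mathcal Z$ with

$$F(Z)+c\big(k^{2.96}s^2+k^{1.01}b+k^{1.97}h+k^{1.27}(u_0+u_{k+1})\big)\le F_0+CU .$$

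Since $F(Z)\ge F_0$, it follows that

$$|s|\le Ck^{-1.77},\qquad b\le Ck^{-1.59},\qquad h\le Ck^{-2.55},\qquad u_0+u_{k+1}\le Ck^{-1.85}.$$

**Step 7: conclusions.** Apart from the outer graphs in Step 5, the shadows have moved by at most $C(\sigma b+h+k\rho)=o(k^{-2})$.

The arc $A_k$ lies in translates of $\alpha_k$ and $\alpha_{k+1}$ whose straightenings lie in $t\le0$. Hence $0\le t_*\le\sigma b$. The total variation of $t$ is at most $k+2+b$. With the slope bounds, this proves (1) and (2).

Apply Lemma 3 to $Z$ and $Z^*$, whose midpoint lies in $\mathcal Z$. For $i=i_\pm$ and $f=d_i-d_i^*$ we get

$$\int_0^1\Big(Tf'^2+\frac{f^2}{(d_i+d_i^*)^2}\Big)dt\le CU .$$

Suppose $|f(u_\pm)|\ge d_\pm/2$. Then $|f|\ge d_\pm/4$ on a subinterval of $I_\pm$ of length at least

$$c\min(1,Td_\pm^2/U)\ge ck^{-0.48},$$

by Lemma 4. On this subinterval $d_i^*\le d_\pm$, so the second integrand is at least $1/81$. This contradicts $U=k^{-0.58}$. Hence $d_{i_\pm}(u_\pm)\ge ck^{-1.51}$.

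Let $\zeta_\pm$ be the midpoint of this gap. Since $\sigma\delta=k^{-1.57}$, the inner arcs miss the rectangles in (3), and exactly $i_\pm$ of them pass below. By (L4), these are the arcs labelled $1,\dots,i_\pm$.

Since $u_0$ and $u_{k+1}$ are small, the outer arcs have $|z|\ge cj\theta\gg\sigma$ over these $t$-intervals. They too miss the rectangles. By (L4), $\alpha_0$ passes below and $\alpha_{k+1}$ passes above. This proves (3). ∎

**Corollary 9.** *Let $X_\mu$, $0\le\mu\le1$, be a smooth isotopy of symmetric curves with $\mathcal E_*(X_\mu)\le F_0+U$. If the initial curve is locked, then every $X_\mu$ is locked.*

*Proof.* By uniform continuity, it suffices to treat a parameter interval that starts at a locked curve and on which the coordinates and the total variation of $t$ change by less than $k^{-3}$. Apply Proposition 8 at the start of the interval.

Throughout the interval, (L1) holds, and the shadow misses the segments $|t-u_\pm|\le3\delta$, $z=\zeta_\pm$. Each of the $k+2$ arcs meets every level in these two $t$-windows.

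Call a level *clean* if the quotient curve meets it transversally in exactly $k+2$ points. The total variation of $t$ stays below $k+2+\delta/5$. By the area formula and Sard's theorem, at each $\mu$ there is a clean level within $\delta/2$ of each of $u_\pm$.

A clean level remains clean for nearby $\mu$. Between two clean levels in one window, the curve is a string link whose two groups are separated by $z=\zeta_\pm$.

By compactness, we can therefore cross the parameter interval by finitely many isotopies with fixed levels and finitely many changes of level. Both operations preserve (L2) and (L4). They preserve (L5) by Lemma 6(1). Finally, $|t_*|\le2k^{-2}$ throughout, which gives (L3) for the chosen levels. ∎

## 7. Proof of the theorem

Let $\mathcal C$ be the set of smooth embedded symmetric curves joined to $X_0$ by a smooth symmetric isotopy along which $\mathcal E_*\le F_0+U$. By Lemma 5, $X_0\in\mathcal C$ and all members of $\mathcal C$ are unknotted. By Lemma 6 and Corollary 9, they are locked. By Step 1 above, their lengths per period lie in $[k/2,2k]$.

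Let $\overline{\mathcal C}$ be the $W^{1,2}$-closure of the constant-speed members of $\mathcal C$. If a bi-Lipschitz curve is a $W^{1,2}$-limit of members of $\mathcal C$, then its constant-speed reparametrization lies in $\overline{\mathcal C}$. Indeed, the reparametrized curves converge uniformly and their speeds converge.

**Existence of a minimizer.** Take a minimizing sequence for $E$ in $\overline{\mathcal C}$. After passing to a subsequence, it converges uniformly to a curve $X$, and its speeds converge to some $\lambda\ge k/2$. Then $|X'|\le\lambda$. Fatou's lemma gives

$$\iint\Big(\frac{\lambda^2}{|X(u)-X(u')|^2}-\frac1{|u-u'|^2}\Big)du\,du'\le\inf_{\overline{\mathcal C}}E<\infty,$$

where $|u-u'|$ is distance in $\mathbb R/m\mathbb Z$.

The inner integral diverges at every point where $|X'(u)|<\lambda$. So $|X'|=\lambda$ almost everywhere, and the convergence is strong in $W^{1,2}$. Thus $X\in\overline{\mathcal C}$, and $X$ minimizes $E$ there. By Lemmas 2 and 5,

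$$c\Lambda k^2\le\mathcal E_*(X)\le\mathcal E(X)\le F_0+2/k . \tag{10}$$

In particular, $E(X)\to\infty$ as $k\to\infty$. By (E2), $X$ is bi-Lipschitz and lies in $W^{3/2,2}$.

**Criticality.** Let $\xi\in W^{3/2,2}\cap W^{1,\infty}$ be a field along $X$, tangent to $S$, with $\xi(u+1)=g\xi(u)$. Since $X$ is bi-Lipschitz, $\xi=Y\circ X$ for a Lipschitz field $Y$ on $\mathbb R^4$. By averaging, we may take $Y$ equivariant.

Mollify $Y$ and take convex combinations, using Mazur's lemma. This gives smooth equivariant fields $Y_n$, bounded in $C^1$ near $S$, with $Y_n\circ X\to\xi$ in $W^{1,2}$.

Let $\Pi$ be radial projection onto $S$. There is $\mu_0>0$, independent of $n$, such that for $|\mu|\le\mu_0$ the maps $\Pi\circ(\mathrm{id}+\mu Y_n)$ are equivariant diffeomorphisms of $S$ that change $\mathcal E_*$ by at most $U/4$ on $\mathcal C$. By (10), members of $\mathcal C$ close to $X$ have $\mathcal E_*\le F_0+U/2$. So their images under these maps remain in $\mathcal C$.

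Passing to the limit, first in the curve and then in $n$, shows that $\Pi(X+\mu\xi)$ has a reparametrization in $\overline{\mathcal C}$. By minimality and (E2), $dE(X)\xi=0$.

The linear functional $dE(X)$ is invariant under $\xi\mapsto g\xi(\cdot-1)$. Averaging over $\mathbb Z_m$ shows that it vanishes on all fields of this regularity tangent to $S$, symmetric or not. By (E1), the stereographic images of $X$ are critical in $\mathbb R^3$. By (E3), they are real-analytic, and so is $K=X(\mathbb R/m\mathbb Z)$.

**Knot type.** Members of $\mathcal C$ close to $X$ lie in a tubular neighbourhood of $K$ with winding number one. They are unknotted. A satellite of a nontrivial knot with nonzero winding number is nontrivial, so $K$ is unknotted.

**The barrier.** Consider a smooth equivariant isotopy starting at $K$ along which $\mathcal E\le\mathcal E(X)+U/2$. Extend it to an equivariant ambient isotopy, and apply this to members of $\mathcal C$ converging to $X$.

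By (10) and the continuity of $\mathcal E_*$, the images of sufficiently close members remain in $\mathcal C$. So every curve of the isotopy has a parametrization in $\overline{\mathcal C}$, and hence has energy at least $E(K)$.

Therefore any equivariant isotopy to a curve of lower energy must exceed the energy $E(K)+\pi mU/(2\varepsilon)$. Taking $k$ large and rescaling $S$ to the unit sphere proves the theorem. ∎
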